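\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\on}{\text{ on }}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\bdim}{bdim}
\DeclareMathOperator{\vdim}{vdim}

\newcounter{counter}
\theoremstyle{plain}
\newtheorem{theorem}[counter]{Theorem}
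\newtheorem{proposition}[counter]{Proposition}
\newtheorem{lem}[counter]{Lemma}
\newtheorem{cor}[counter]{Corollary}

\begin{document}

\title[Negative $K$-theory and Berkovich dimension]{Negative $K$-theory and the dimension of the Berkovich space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $K$-theory and the homotopy $K$-theory of a quasi-compact quasi-separated scheme vanish in degrees less than $-d$, where $d$ is the covering dimension of its Berkovich space. This dimension is at most the valuative dimension, which gave the best previous bound, and it can be finite when the latter is infinite. A converse shows that the new bound is optimal whenever it is finite.
\end{abstract}

\maketitle

\section{Introduction}

In this note we determine a dimension function which controls the negative $K$-groups of schemes that need not be noetherian. For a commutative ring $A$ let $\sM(A)\subseteq[0,\infty]^A$ be the closed subspace of maps $v$ satisfying
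\[
v(0)=\infty,\quad v(1)=0,\quad v(ab)=v(a)+v(b),\quad v(a+b)\ge\min(v(a),v(b)).
\]
This is the Berkovich spectrum of $A$ for the trivial norm \cite{Berkovich}. For a quasi-compact quasi-separated (qcqs) scheme $X$ these spaces glue to a compact Hausdorff space $X^\beth$, as in \cite{Thuillier}. We call its covering dimension the \emph{Berkovich dimension} $\bdim X$. We write $K$ for non-connective $K$-theory and $KH$ for homotopy $K$-theory.

\begin{theorem}\label{mainthm}
Let $X$ be a qcqs scheme and let $d\ge0$ be an integer with $\bdim X\le d$. Then
\begin{enumerate}
\item[(i)] $K_i(X)=KH_i(X)=0$ for $i<-d$,
\item[(ii)] $K_i(X)\to K_i(X\times\AA^m)$ is an isomorphism for $i\le-d$ and $m\ge0$,
\item[(iii)] $K_{-d}(X)\cong KH_{-d}(X)\cong H^d(X^\beth,\ZZ)$.
\end{enumerate}
\end{theorem}

For noetherian $X$ the Berkovich dimension is the Krull dimension (Corollary~\ref{cor.noeth}), and (i) answers Weibel's question \cite[Qu.~2.9]{Weibel}. In this case the vanishing of $KH$ is due to Kerz--Strunk \cite[Thm.~1]{KS}, and the whole theorem, with cdh-cohomology in (iii), is due to Kerz--Strunk--Tamme \cite[Thm.~B, Cor.~D]{KST}. In general one cannot use the Krull dimension: for each $d\ge2$ Kelly \cite{Kelly} has constructed a one-dimensional ring with $K_{-d}\ne0$. The best bound known so far is Jaffard's valuative dimension $\vdim X$. For $KH$ this follows from \cite{KM,EHIK}. Kelly--Saito--Tamme \cite[Thm.~B]{KSaT} proved (i) and (ii) for $K$ with $d=\vdim X$; they also allow spectral schemes, which we do not treat.

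We always have $\bdim X\le\vdim X$ (Proposition~\ref{prop.dim}), and the difference can be infinite. For example, a valuation ring has Berkovich dimension at most one, whatever its rank.

\begin{cor}\label{cor1}
Let $A$ be a valuation ring, a product of valuation rings such as $\widehat\ZZ$, or the ring of holomorphic functions on a connected non-compact Riemann surface. Let $X$ be a quasi-separated scheme of finite type over $A$ with fibers of dimension at most $n$. Then $K_i(X)=KH_i(X)=0$ for $i<-n-1$.
\end{cor}

Each of these three classes contains rings of infinite Krull dimension, for which the valuative dimension gives no bound on a flat $X\ne\emptyset$ surjecting onto $\Spec A$. Our second theorem says that a finite Berkovich dimension is detected by the $K$-theory of relative curves.

\begin{theorem}\label{converse}
Let $X$ be a non-empty qcqs scheme of finite Berkovich dimension $d$ and let $n\ge1$. Every quasi-separated $X$-scheme $Y$ of finite type with fibers of dimension at most $n$ satisfies $K_i(Y)=KH_i(Y)=0$ for $i<-d-n$. There is such a $Y$, affine, flat and of finite presentation over $X$, with
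\[
K_{-d-n}(Y)\cong KH_{-d-n}(Y)\ne0 .
\]
For $n=1$ one can take a double cover of the affine line over an affine open of $X$.
\end{theorem}

Thus Theorem~\ref{mainthm} is optimal in the following sense. Let $\delta$ be a function from qcqs schemes to $\ZZ\cup\{\infty\}$ such that $\delta(Y)\le\delta(X)+1$ whenever $Y\to X$ is of finite type with fibers of dimension at most one. Suppose that $K_i(X)$, or $KH_i(X)$, vanishes for all $X$ and all $i<-\delta(X)$. Both $\vdim$ and $\bdim$ are such functions. Then $\delta(X)\ge\bdim X$ for every non-empty $X$ with $\bdim X<\infty$. We do not know whether this last finiteness assumption can be dropped.

The proofs in \cite{KS,KST,KSaT} use a dimension that does not grow under blow-ups, and the Berkovich dimension does not have this property. We instead show that the obstruction to gluing $K$-theory from an open subset and the formal completion of its complement is the spectrum of global sections of a connective sheaf on a compact subspace of $X^\beth$. The main inputs are the pro-cdh descent theorem of \cite{KSaT} and the results of Kelly--Morrow on valuation rings \cite{KM}. The obstruction is a form of continuous $K$-theory. For rigid spaces over a discretely valued field, its relation to Berkovich spaces was conjectured by Kerz \cite[Conj.~14]{KerzICM} and established by Dahlhausen \cite{Dahlhausen}, from whom we take the use of the limit of admissible blow-ups. The spectra that appear as stalks are close to those in Scholze's work \cite{Scholze}. For varieties, the cohomology of Berkovich spaces is compared with cdh-cohomology in \cite{MV}.

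\section{Some dimension theory}

A point of $X^\beth$ is a morphism $\Spec\sO\to X$, where $\sO$ is the ring of integers of a field that is complete for a real, possibly trivial, valuation, taken up to extension of valued fields. If $U\subseteq X$ is a quasi-compact open or a closed subscheme, then $U^\beth$ is closed in $X^\beth$. A finite affine open cover of $X$ gives a finite closed cover of $X^\beth$, and this determines the topology. Localizations and quotients of $A$ give closed subspaces of $\sM(A)$, and $\sM$ turns filtered colimits into limits. For $g=(g_1,\dots,g_r)\in A^r$ with $r\ge1$ we define the \emph{link}
\[
L(g)=\{v\in\sM(A)\mid \min\nolimits_j v(g_j)=1\}.
\]
It is compact, and scaling identifies $L(g)\times\RR_{>0}$ with an open subset of $\sM(A)$.

We use the following facts about the covering dimension of a compact Hausdorff space $T$. By convention $\dim\emptyset=-1$, and ``$m$-connective'' means that the homotopy groups, or homotopy sheaves, vanish in degrees $<m$.
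\begin{enumerate}
\item[(D1)] The condition $\dim\le d$ passes to closed subspaces, to finite unions of closed subspaces and to cofiltered limits. If a closed subset $T_0\subseteq T$ and all closed subsets disjoint from $T_0$ have dimension $\le d$, then $\dim T\le d$. See \cite[Ch.~3]{Engelking}.
\item[(D2)] We have $\dim T\le d$ if and only if every $d$-connective sheaf of spaces on $T$ has a global section. In this case the global sections of an $m$-connective sheaf of spectra, or of spaces if $m\ge d$, are $(m-d)$-connective. See \cite[7.2.1.7, 7.2.3.6, 7.2.3.7]{HTT}. In particular, abelian sheaves have no cohomology above degree $d$.
\item[(D3)] If $0\le\dim T=d<\infty$, then $H^d_c(\Omega,\ZZ)\ne0$ for some open $\Omega\subseteq T$. This is Alexandroff's theorem, see \cite[Appendix]{Nagami}.
\end{enumerate}
In (D3) one can take $\Omega$ from any given basis. Indeed, the extension by zero $\ZZ_\Omega$ is a quotient of a direct sum of sheaves $\ZZ_{\Omega'}$ with $\Omega'$ in the basis, and $H^d(T,-)$ is right exact and preserves direct sums. By (D1), $\bdim X$ is the maximum of the Berkovich dimensions of the members of a finite affine open cover.

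\begin{proposition}\label{prop.dim}
Let $X$ be a qcqs scheme and let $A\ne0$ be a ring.
\begin{enumerate}
\item[(i)] If $Y\to X$ is a morphism of qcqs schemes whose residue field extensions have transcendence degree at most $n$, then $\bdim Y\le\bdim X+n$.
\item[(ii)] $\bdim X\le\vdim X$.
\item[(iii)] $\dim L(g)+1\le\bdim A$ for all $g\in A^r$, and $\bdim A=1+\sup_{f\in A}\dim L(f)$.
\end{enumerate}
\end{proposition}

The proof uses a classical criterion of N\"obeling.

\begin{lem}\label{lem.proj}
Let $T\subseteq[0,\infty]^\Lambda$ be closed. If the projection of $T$ to any $d+1$ of the coordinates has empty interior, then $\dim T\le d$.
\end{lem}

\begin{proof}
By (D1) we may assume that $\Lambda$ is finite. Identify $[0,\infty]$ with $[0,1]\subseteq\RR$. The set of $c\in\RR^\Lambda$ such that some point of $T-c$ has $d+1$ rational coordinates is a countable union of nowhere dense sets. So a translate of $T$ lies in the space of points with at most $d$ rational coordinates, which has dimension at most $d$ \cite[Sec.~1.5]{Engelking}.
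\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.dim}]
(i) We may assume that $X=\Spec A$ and $Y=\Spec B$, and that $d=\bdim A$ is finite. Consider the fiber of $\varphi\colon\sM(B)\to\sM(A)$ over $v$, and put $\fp=v^{-1}(\infty)$. Any $a_0,\dots,a_n\in B$ satisfy a non-zero polynomial $F$ over $\kappa(\fp)$ in $B\otimes_A\kappa(\fp)$, since otherwise this ring would have a residue field of transcendence degree $>n$. If $w$ is in the fiber and all $w(a_j)$ are finite, then two terms of $F(a_0,\dots,a_n)$ have the same finite value. So $(w(a_0),\dots,w(a_n))$ lies in a finite union of hyperplanes depending only on $F$ and $v$. By Lemma~\ref{lem.proj} the fiber has dimension $\le n$.

Now let $\sF$ be a $(d+n)$-connective sheaf of spaces on $\sM(B)$. By proper base change \cite[7.3.1.18]{HTT} and (D2), the stalks of $\varphi_*\sF$ are $d$-connective. Hence $\sF$ has a global section, and $\dim\sM(B)\le d+n$ by (D2).

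(ii) We may assume that $X=\Spec A$. Recall that $\vdim A$ is the supremum of the ranks of the valuation rings of $\kappa(\fp)$ containing $A/\fp$, for all primes $\fp$ \cite[Sec.~2.3]{EHIK}. Suppose that $\bdim A>d\ge0$. By Lemma~\ref{lem.proj} there are $a_0,\dots,a_d\in A$ such that the image of $\sM(A)$ in $[0,\infty]^{d+1}$ has an interior point $(c_0,\dots,c_d)$. After perturbing and scaling, the $c_j$ are positive integers. For large $k$ choose $v_k\in\sM(A)$ with $v_k(a_0)=c_0$ and $v_k(a_j)=c_j+k^{-j}$ for $j\ge1$. Along a non-principal ultrafilter the $v_k$ define a non-negative valuation $v$ on $A$ with values in an ultrapower of $\RR$. Let $\varepsilon$ be the class of $(1/k)_k$. The value group of $v$ contains $c_0$ and the elements $c_0v(a_j)-c_jv(a_0)=c_0\varepsilon^j$ for $1\le j\le d$. These lie in $d+1$ different archimedean classes, so $\vdim A>d$.

(iii) For the first claim we may assume that $\bdim A<\infty$ and $L(g)\ne\emptyset$. Then $e=\dim L(g)$ is finite. By (D3) there is an open $\Omega\subseteq L(g)$ with $H_c^{e+1}(\Omega\times\RR_{>0},\ZZ)=H^e_c(\Omega,\ZZ)\ne0$. So $\bdim A\ge e+1$ by (D2).

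For the second claim, the closed subset $T_0=\sM(A)\cap\{0,\infty\}^A$ is zero-dimensional. A closed subset disjoint from $T_0$ is covered by finitely many sets $\{c^{-1}\le v(f)\le c\}\cong L(f)\times[c^{-1},c]$, each of dimension at most $\dim L(f)+1$. Now apply (D1).
\end{proof}

\begin{lem}\label{lem.ex}
The rings $A$ in Corollary~\ref{cor1} have Berkovich dimension at most one.
\end{lem}

\begin{proof}
We show that $\dim L(f)\le0$ for all $f\in A$. If $A$ is a valuation ring, any $v\in L(f)$ is given by $v(a)=\sup\{m/n\mid a^n\in f^mA\}$, so $L(f)$ has at most one point. Let $A=\prod_{i\in I}V_i$ be a product of valuation rings. The values of $v\in L(f)$ on idempotents define an ultrafilter on $I$, and $v$ factors through the corresponding ultraproduct, which is a valuation ring. So $L(f)$ embeds in the profinite set $\beta I$. Finally, for any ring, $L(f)$ is unchanged by $f$-adic completion, as every $v\in L(f)$ extends uniquely by continuity. If $f\ne0$ is a holomorphic function, this completion is the product of the complete local rings at the zeros of $f$, by the Mittag-Leffler theorem. So the previous case applies.
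\end{proof}

\section{Some reductions}

We isolate the properties of $K$-theory that we need. Derived rings are simplicial commutative rings. Let $E$ be a presheaf of spectra on qcqs derived schemes. Let $Y$ be such a scheme with functions $g=(g_1,\dots,g_r)$, that is, with a map to $\Spec\ZZ[t_1,\dots,t_r]$. Let $Y_n$ be the derived pull-back of the subscheme defined by $(t_1^n,\dots,t_r^n)$, and put
\begin{align*}
E(Y\on g)&=\fib\bigl(E(Y)\to E(Y\setminus V(g))\bigr),\\
\Phi(Y,g)&=\cofib\bigl(E(Y\on g)\to\lim\nolimits_nE(Y_n)\bigr).
\end{align*}
We use the same notation for derived rings. For an ideal $\fb$ of a ring $B$ we put $E(B,\fb)=\fib(E(B)\to E(B/\fb))$. Throughout this section we assume the following.
\begin{enumerate}
\item[(E1)] $E$ is a Zariski sheaf and preserves filtered colimits of derived rings.
\item[(E2)] If $Y'\to Y$ is proper, locally almost of finite presentation and an isomorphism over $Y\setminus V(g)$, then $\Phi(Y,g)\to\Phi(Y',g)$ is an equivalence.
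\item[(E3)] If a map of derived rings $B\to B'$ is surjective on $\pi_0$, with kernel consisting of nilpotent elements, then $E(B)\to E(B')$ has $1$-connective fiber.
\item[(E4)] If a map of rings $B\to B'$ sends an ideal $\fb$ isomorphically to an ideal of $B'$, then $E(B,\fb)\to E(B',\fb)$ has $1$-connective fiber.
\item[(E5)] $E(V)$ is $1$-connective if $V$ is a field or a valuation ring of rank one.
\end{enumerate}

\begin{proposition}\label{prop.van}
Let $X$ be a qcqs scheme with $\bdim X\le d$, where $d\ge0$, and let $U\subseteq X$ be a quasi-compact open. Then the fiber of $E(X)\to E(U)$ is $(1-d)$-connective. In particular, $E(X)$ is $(1-d)$-connective.
\end{proposition}

We deduce this from the following statement about links, which is the heart of the argument.

\begin{proposition}\label{prop.link}
Let $A$ be a ring and let $g\in A^r$. If $\dim L(g)\le e$, where $e\ge-1$, then $\Phi(A,g)$ is $(1-e)$-connective.
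\end{proposition}

Both proofs use the next lemma. For a derived ring $B$ with functions $g$ we put $\bar B=(\pi_0B/(g))_{\rm red}$.

\begin{lem}\label{lem.lim}
The map $\lim_nE(B_n)\to E(\bar B)$ has $1$-connective fiber.
\end{lem}

\begin{proof}
By (E3) the spectra $F_n=\fib(E(B_n)\to E(\bar B))$ are $1$-connective, and so are the fibers of the maps $F_{n+1}\to F_n$. Hence these maps are surjective on $\pi_1$, and $\lim_nF_n$ is $1$-connective by the Milnor sequence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.van}]
Let $i\le-d$. For every ring $A$ with $\bdim A\le d$ and every $g\in A^r$, the spectrum $\Sigma^{-1}\Phi(A,g)$ is $(1-d)$-connective by Propositions~\ref{prop.dim}(iii) and~\ref{prop.link}. For $g=(f)$ it is the fiber of $E(A)\to E(A[1/f])\oplus\lim_nE(A_n)$. As $i\le0$, Lemma~\ref{lem.lim} and (E3) show that
\begin{equation}\label{eq.inj}
\pi_iE(A)\to\pi_iE(A[1/f])\oplus\pi_iE(A/f)
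\end{equation}
is injective.

Suppose that $\xi\in\pi_iE(A)$ is non-zero. Consider the pairs $(\fa,S)$ of an ideal and a multiplicative subset of $A$ such that $\xi$ stays non-zero over $A'=S^{-1}(A/\fa)$. By (E1) and Zorn's lemma there is a maximal pair. As $\bdim A'\le d$, we can apply \eqref{eq.inj} to $A'$, and we find that every $f\in A$ lies in $S$ or in $\fa$. So the non-zero ring $A'$ is a field, contradicting (E5). Hence $\pi_iE(A)=0$.

Applying this to $\bar A$ and using Lemma~\ref{lem.lim}, we get $\pi_i\lim_nE(A_n)=0$ for any $g\in A^r$. The fiber sequence
\[
\Sigma^{-1}\Phi(A,g)\to E(A\on g)\to\lim\nolimits_nE(A_n)
\]
now shows that $E(A\on g)$ is $(1-d)$-connective.

Finally, choose opens $U=U_0\subseteq\dots\subseteq U_k=X$ with $U_j=U_{j-1}\cup\Spec A^{(j)}$. The open $U_{j-1}\cap\Spec A^{(j)}$ is quasi-compact, so it is the complement of some $V(g)$. By Zariski descent the fiber of $E(U_j)\to E(U_{j-1})$ is $E(A^{(j)}\on g)$, which is $(1-d)$-connective.
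\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.link}]
Choose a polynomial ring $P$ over $\ZZ$ on a set of variables containing $t_1,\dots,t_r$, and a surjection $P\to A$ with $t_j\mapsto g_j$. Let $\fa$ be its kernel and let $J=(t_1,\dots,t_r)$. Then $L(g)$ is the closed subset of $L_P=L(t_1,\dots,t_r)\subseteq\sM(P)$ on which $\fa$ has value $\infty$. For a $P$-scheme $W$ let $W_A$ be its derived base change to $A$. We construct a sheaf on $L_P$ with global sections $\Phi(A,g)$ and study its stalks.

\medskip\noindent\emph{Step 1: a sheaf on the limit of the blow-ups.}
Call an ideal of $P$ \emph{admissible} if it is finitely generated and contains a power of $J$. The blow-ups of $\Spec P$ in admissible ideals form a cofiltered system of integral schemes. Its transition maps are isomorphisms outside $V(J)$. Each of them is a flat base change of a projective morphism of noetherian schemes, so it is proper and locally almost of finite presentation. Let $\fY$ be the limit of this system as a locally ringed space, and let $\fY_0\subseteq\fY$ be the preimage of $V(J)$.

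The space $\fY$ is spectral. Each of its quasi-compact opens is the preimage $[W]$ of a quasi-compact open $W$ of one of the blow-ups. By (E2), $\Phi(W_A,g)$ does not change when $W$ is pulled back to a higher blow-up. Taking the colimit over these pull-backs and using (E1), we get a sheaf of spectra $\sF$ on $\fY$ with
\[
\sF([W])\simeq\Phi(W_A,g).
\]
This spectrum vanishes if $W$ does not meet $V(J)$. So $\sF$ is the direct image of a sheaf on $\fY_0$, which we also call $\sF$.

\medskip\noindent\emph{Step 2: a continuous map $\nu\colon\fY_0\to L_P$.}
For $y\in\fY_0$ the local ring $\sO_y$ is a subring of the fraction field of $P$ in which every admissible ideal becomes principal. Choose a valuation $w$ of this field dominating $\sO_y$, and put $\gamma=\min_jw(t_j)>0$. The formula
\[
\nu_y(a)=\sup\{m/n\mid m\ge0,\ n\ge1,\ nw(a)\ge m\gamma\}
\]
defines a point $\nu_y\in L_P$. The ideals $J$ and $(a^n)+J^m$ are admissible and $\sO_y$ is local, so at least one of the conditions
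\[
a^n\in J^m\sO_y,\qquad J^m\subseteq a^n\sO_y
\]
holds. Both are open conditions on $y$. The first implies $\nu_y(a)\ge m/n$ and the second implies $\nu_y(a)\le m/n$. Hence the sets $\{y\mid\nu_y(a)>s\}$ and $\{y\mid\nu_y(a)<s\}$ are open, and $\nu$ is continuous. Put $\sG=\nu_*\sF$. Then $\sG(L_P)=\Phi(A,g)$.

\medskip\noindent\emph{Step 3: the neighborhoods of a point.}
Fix $x\in L_P$ and choose $t\in\{t_1,\dots,t_r\}$ with $x(t)=1$. Put $\fp=x^{-1}(\infty)$, extend $x$ to $P_\fp$, and let
\[
\fn=\{h\in P_\fp\mid x(h)>0\}.
\]
Call $Q=P[a_1/b,\dots,a_k/b]\subseteq P_\fp$ a \emph{chart} if $b\notin\fp$, all $a_l/b$ lie in $\fn$, and $(b,a_1,\dots,a_k)$ is admissible. Then $\Spec Q$ is open in the blow-up of this ideal, and $[\Spec Q]=\{y\mid Q\subseteq\sO_y\}$. Every finite subset of $\fn$ lies in a chart: choose a common denominator $b\notin\fp$ and adjoin all $t_j^m/b$ for some $m>x(b)$. So the charts form a filtered system with union $P+\fn$.

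We claim that the opens $[\Spec Q]\cap\fY_0$ and the opens $\nu^{-1}(\Omega)$, for $\Omega$ an open neighborhood of $x$, are mutually cofinal. Given $Q$, the set
\[
\Omega_Q=\{v\in L_P\mid v(a_l)>v(b)\text{ for all }l\}
\]
is an open neighborhood of $x$. The ideal $(b,a_1,\dots,a_k)\sO_y$ is generated by one of the listed elements, and if $\nu_y\in\Omega_Q$ this element must be $b$. So $\nu^{-1}(\Omega_Q)\subseteq[\Spec Q]$. For the converse it suffices to consider subbasic neighborhoods. If $x(a)>m/n$, then $a^n/t^m\in\fn$, and for a chart $Q$ containing this element we have $\nu_y(a)\ge m/n$ on $[\Spec Q]\cap\fY_0$. If $x(a)<m/n$, then all $t_j^m/a^n$ lie in $\fn$, and for a chart containing them we have $\nu_y(a)\le m/n$ on $[\Spec Q]\cap\fY_0$. This proves the claim. Consequently
\begin{equation}\label{eq.stalk}
\pi_i\sG_x\cong\colim_Q\pi_i\Phi(Q\otimes^{\rm L}_PA,g).
\end{equation}

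\medskip\noindent\emph{Step 4: the stalks.}
Suppose first that $x\notin L(g)$, and choose $a\in\fa\setminus\fp$. There is a chart $Q$ containing all $t_j^m/a$ for some $m$. Then the $g_j$ are nilpotent on $W_A$ for every $W$ lying over $\Spec Q$. Applying (E2) to $\emptyset\to W_A$ gives $\Phi(W_A,g)=0$. So $\sG$ vanishes on $\Omega_Q$. It follows that $\sG$ is the direct image of its restriction to $L(g)$.

Now suppose that $x\in L(g)$, that is, $\fa\subseteq\fp$. In \eqref{eq.stalk} we may restrict to charts containing all $t_j^2/t$, on which $V(J)=V(t)$. For a derived algebra $B$ over such a chart we have $\bar B=(\pi_0B/t)_{\rm red}$, and we put
\[
\Psi(B)=\cofib\bigl(E(B)\to E(B[1/t])\oplus E(\bar B)\bigr)\simeq\cofib\bigl(E(B\on g)\to E(\bar B)\bigr).
\]
By Lemma~\ref{lem.lim} the map $\Phi(B,g)\to\Psi(B)$ is an isomorphism on $\pi_i$ for $i\le0$. By (E1) the functor $\Psi$ preserves filtered colimits. So for $i\le0$ we get $\pi_i\sG_x\cong\pi_i\Psi(C)$, where $C=(P+\fn)\otimes_P^{\rm L}A$.

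\begin{lem}\label{lem.stalk}
$\Psi(C)$ is $1$-connective.
\end{lem}

Granting the lemma, $\sG$ is the direct image of a $1$-connective sheaf on $L(g)$. By (D2) its global sections $\Phi(A,g)$ are $(1-e)$-connective, and they vanish if $L(g)$ is empty.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.stalk}]
Let $V$ be the valuation ring of $x$ in $\kappa=\kappa(\fp)$. It has rank one, as $x(t)=1$. Note that $\fa P_\fp\subseteq\fp P_\fp\subseteq\fn$, and consider the maps
\[
C\longrightarrow B=(P+\fn)/\fa P_\fp\longrightarrow R=(P+\fn)/\fp P_\fp\longrightarrow V .
\]
By (E5) the spectrum $\Psi(V)=\cofib(E(V)\to E(\kappa)\oplus E(V/\fm_V))$ is $1$-connective. It remains to show that each of the three maps has $1$-connective fiber after applying $\Psi$.

The kernel of the surjection $\pi_0C\to B$ is $\fa P_\fp/\fa(P+\fn)$. It has square zero, since $(\fa P_\fp)^2\subseteq\fa\fn$. So (E3) applies to $C\to B$ and to $C[1/t]\to B[1/t]$, while $\bar C=\bar B$. This settles the first map.

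The kernel of $B\to R$ is $\fb=\fp P_\fp/\fa P_\fp$, on which $t$ acts invertibly. Hence $\bar B=\bar R$, and $\fb$ maps isomorphically to an ideal of $B[1/t]$. The fiber of $\Psi(B)\to\Psi(R)$ is the cofiber of $E(B,\fb)\to E(B[1/t],\fb)$, which is $2$-connective by (E4).

Finally, $R=P/\fp+\fm_V\subseteq V$. As $V$ has rank one, $R[1/t]=\kappa$ and $\fm_V$ is the radical of $tR$. So $\Psi(R)$ is the cofiber of $E(R,\fm_V)\to E(\kappa)$, and $\Psi(V)$ is the cofiber of $E(V,\fm_V)\to E(\kappa)$. By (E4) the fiber of $\Psi(R)\to\Psi(V)$ is $2$-connective.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}

For a qcqs scheme $X$ let $\sH(X)$ be the spectrum $R\Gamma(X^\beth,\ZZ)$. It depends only on $X_{\rm red}$, and we extend $\sH$ to derived schemes by truncation. By continuity of the cohomology of compact spaces, $\sH$ turns cofiltered limits with affine transition maps into colimits. If $V$ is a field or a valuation ring of rank one, then $\sM(V)$ is a point or an interval, so $\sH(V)=\ZZ$.

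\begin{lem}\label{lem.H}
The presheaf $\sH$ sends Nisnevich squares, abstract blow-up squares and Milnor squares to cartesian squares.
\end{lem}

\begin{proof}
Let $\varphi\colon T'\to T$ be a map of compact Hausdorff spaces which is bijective over the complement of a closed subset $T_0$. Then $R\Gamma(T,T_0;\ZZ)\simeq R\Gamma(T',\varphi^{-1}T_0;\ZZ)$. So in each case it suffices to check such a bijectivity.

Let $X'\to X$ be \'etale and an isomorphism over $Z=(X\setminus U)_{\rm red}$. A point outside $U^\beth$ is a map $\Spec\sO\to X$ sending the closed point to $Z$. It lifts uniquely to $X'$ because $\sO$ is henselian.

Let $X'\to X$ be proper and an isomorphism outside a closed subscheme $Z$. A point outside $Z^\beth$ lifts uniquely by the valuative criterion.

Let $B\to B'$ and $\fb$ be as in (E4). If $v\in\sM(B)$ lies outside $\sM(B/\fb)$, then $v(b)<\infty$ for some $b\in\fb$. As $B[1/b]=B'[1/b]$, the valuation $v$ extends uniquely to $B'$. For $c\in B'$ we have $v(b)+nv(c)=v(bc^n)\ge0$ for all $n$, so $v(c)\ge0$.
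\end{proof}

The rank of a perfect complex gives a natural map $K_{\ge0}(X)\to H^0(X^\beth,\ZZ)\to\sH(X)$. On schemes of finite type over $\ZZ$, the presheaf $\sH$ is a cdh-sheaf by Lemma~\ref{lem.H}, and $KH$ is the cdh-sheafification of $K_{\ge0}$ by \cite[Thm.~6.3]{KST}. So on these schemes we get a map $K\to KH\to\sH$. By noetherian approximation it extends to a map $\rho\colon K\to\sH$ on all qcqs schemes, and by truncation to derived schemes. Fix $m\ge0$ and define
\[
E(Y)=\fib\bigl(K(Y\times\AA^m)\to K(Y)\xrightarrow{\ \rho\ }\sH(Y)\bigr),
\]
where the first map is restriction to the zero section. We check the conditions of the previous section.

By Lemma~\ref{lem.H}, $\sH$ satisfies (E1)--(E4), and the fibers in (E3) and (E4) are zero. So for these four conditions it suffices to consider $K(-\times\AA^m)$. They are stable under the product with $\AA^m$, so it suffices to consider $K$. Condition (E1) is standard. For $Y'\to Y$ as in (E2), the theorem of Kelly--Saito--Tamme \cite[Thm.~A]{KSaT} states that the square of pro-spectra formed by $K(Y)$, $K(Y')$, $\{K(Y_n)\}_n$ and $\{K(Y_n')\}_n$ is weakly cartesian. In particular the square of limits is cartesian. As $Y'\to Y$ is an isomorphism outside $V(g)$, this gives (E2).

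For (E3), recall that $K_i(B)=K_i(\pi_0B)$ for $i\le1$, and that dividing by a nil ideal induces an isomorphism on $K_i$ for $i\le0$ and a surjection on $K_1$. Condition (E4) is the excision theorem of Bass and Milnor: the map $K_i(B,\fb)\to K_i(B',\fb)$ is bijective for $i\le0$ and surjective for $i=1$. See \cite[Ch.~II, III]{KBook} and \cite[Sec.~2]{LT}.

For a valuation ring $V$, Kelly--Morrow \cite[Thm.~3.3]{KM} show that $K(V)$ is connective and that $K(V)\simeq K(\AA^m_V)$. If $V$ has rank at most one, $\rho$ identifies $K_0(V)=\ZZ$ with $\sH(V)$. So $E(V)=\tau_{\ge1}K(V)$, and (E5) holds.

By Proposition~\ref{prop.van}, $E(X)$ is $(1-d)$-connective. Hence for all $m\ge0$ the maps
\[
K_i(X\times\AA^m)\to H^{-i}(X^\beth,\ZZ),\qquad i\le-d,
\]
are isomorphisms. The target vanishes for $i<-d$ by (D2). This proves all assertions about $K$. The spectrum $KH(X)$ is the colimit of the simplicial spectrum $K(X\times\Delta^\bullet)$, whose terms are $(-d)$-connective and whose $\pi_{-d}$ is constant. So $KH(X)$ is $(-d)$-connective with $KH_{-d}(X)=K_{-d}(X)$. This completes the proof of Theorem~\ref{mainthm}. \qed

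\medskip

Corollary~\ref{cor1} follows from Theorem~\ref{mainthm}, Proposition~\ref{prop.dim}(i) and Lemma~\ref{lem.ex}. The same method bounds local cohomology.

\begin{cor}\label{cor.noeth}
If $I$ is a finitely generated ideal of a ring $A$, then $H^i_I(A)=0$ for $i>\bdim A$. For a noetherian scheme $X$ we have $\bdim X=\dim X$.
\end{cor}

\begin{proof}
We apply Proposition~\ref{prop.van} to $E(Y)=\Sigma R\Gamma(Y,\sO)$. Only (E2) is not obvious, and for this we may assume that $Y$ is affine. The fiber $F$ of $R\Gamma(Y,\sO)\to R\Gamma(Y',\sO)$ is almost perfect \cite[Thm.~5.6.0.2]{SAG} and satisfies $F[1/g_j]=0$. Hence each $\pi_iF$ is killed by a power of each $g_j$. So $F$ is both supported on $V(g)$ and $(g)$-complete, which gives (E2). This proves the first claim.

If $A$ is noetherian local of dimension $n$, then $H^n_\fm(A)\ne0$, so $\bdim A\ge n$. Thus $\bdim X\ge\dim X$ for noetherian $X$. The other inequality is Proposition~\ref{prop.dim}(ii), since $\vdim X=\dim X$ by \cite[Prop.~2.3.2]{EHIK}.
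\end{proof}

\section{Proof of Theorem~\ref{converse}}

The vanishing follows from Theorem~\ref{mainthm} and Proposition~\ref{prop.dim}(i). To construct $Y$, choose an affine open $\Spec A\subseteq X$ with $\bdim A=d$. We will find $\alpha,\beta\in A[z]$ such that
\[
B=A[z][y]/(y^2-\alpha y-\beta)
\]
satisfies $H^{d+1}(\sM(B),\ZZ)\ne0$. Then $\bdim B=d+1$ by Proposition~\ref{prop.dim}(i) and (D2), and Theorem~\ref{mainthm}(iii) gives the case $n=1$. Repeating the construction with $B$ in place of $A$ gives the general case.

We first find $k\ge1$ and $a_1,\dots,a_k,b\in A$ such that
\[
\Omega=\{v\in\sM(A)\mid v(a_j)>2v(b)\text{ for }1\le j\le k\}
\]
satisfies $H^d_c(\Omega,\ZZ)\ne0$. For $d=0$ take $k=1$, $a_1=0$ and $b=1$. For $d\ge1$, Proposition~\ref{prop.dim}(iii) gives $f\in A$ with $\dim L(f)=d-1$. The finite intersections of the sets $\{v(a^l)>v(f^m)\}$ and $\{v(f^m)>v(a^l)\}$ form a basis of $L(f)$. By (D3) one of them, say $\Omega_0$, has $H_c^{d-1}(\Omega_0,\ZZ)\ne0$. Let $\Omega=\RR_{>0}\cdot\Omega_0\cong\Omega_0\times\RR$. It is defined in $\sM(A)$ by the same inequalities together with $v(f^2)>v(f)$, so by finitely many inequalities $v(c_j)>v(b_j)$. It takes the required form with $b=\prod_jb_j$ and $a_j=c_jb\prod_{l\ne j}b_l$.

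Now put
\[
\alpha=bz^k,\qquad\beta=b^2z^{2k+1}+\sum_{j=1}^ka_jz^{2j-1}.
\]
For $d=0$ this gives the nodal cubic $y^2-zy=z^3$. The Gauss valuations
\[
w_{v,s}\Bigl(\sum\nolimits_lc_lz^l\Bigr)=\min\nolimits_l\,(v(c_l)+ls),\qquad(v,s)\in\sM(A)\times[0,\infty],
\]
where $0\cdot\infty=0$, form a closed subspace $G\cong\sM(A)\times[0,\infty]$ of $\sM(A[z])$. Let $\Theta\subseteq G$ be the open subset on which $w(\beta)>2w(\alpha)$. Explicitly,
\[
\Theta=\Bigl\{(v,s)\Bigm| v\in\Omega,\ \ 0<s<\min_j\frac{v(a_j)-2v(b)}{2k-2j+1}\Bigr\}\cong\Omega\times\RR .
\]
Thus $H^{d+1}_c(\Theta,\ZZ)\ne0$.

\begin{lem}\label{lem.fiber}
Over a point of $\Theta$ there are two points of $\sM(B)$, one with $w'(y)>w'(\alpha-y)$ and one with $w'(y)<w'(\alpha-y)$. Over a point of $G\setminus\Theta$ there is one point, and it satisfies $w'(y)=w'(\alpha-y)$.
\end{lem}

Let $S\subseteq\sM(B)$ be the preimage of $G$. Let $S_+$ and $S_-$ be its closed subsets defined by $w'(y)\ge w'(\alpha-y)$ and by $w'(y)\le w'(\alpha-y)$. By Lemma~\ref{lem.fiber} both map homeomorphically to $G$, and $S\setminus S_-\cong\Theta$. In particular $S_-$ is a retract of $S$, so $H^{d+1}_c(\Theta,\ZZ)$ injects into $H^{d+1}(S,\ZZ)$. As $\dim\sM(B)\le d+1$, the restriction $H^{d+1}(\sM(B),\ZZ)\to H^{d+1}(S,\ZZ)$ is surjective by (D2). Hence $H^{d+1}(\sM(B),\ZZ)\ne0$, and Theorem~\ref{converse} follows. \qed

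\begin{proof}[Proof of Lemma~\ref{lem.fiber}]
The points over $w=w_{v,s}$ correspond to the distinct irreducible factors of $y^2-\alpha y-\beta$ over the completed residue field of $w$. So there are one or two of them, and they are permuted by the involution $y\mapsto\alpha-y$ of $B$.

Let $w\in\Theta$ and let $w'$ lie over $w$. If $w'(y)=w'(\alpha-y)$, then both values equal $w(\beta)/2>w(\alpha)$, because $y(\alpha-y)=-\beta$. This contradicts $\alpha=y+(\alpha-y)$. So the involution moves $w'$, and the first claim follows.

Let $w\notin\Theta$, so that $w(\beta)\le2w(\alpha)$. It suffices to show that there is only one point over $w$. If $w(\beta)=\infty$, the polynomial is $y^2$ and this is clear. Otherwise $s<\infty$, and the residue field of $w$ is $\kappa(z)$, where $\kappa$ is the residue field of $v$. We show that the polynomial has no root in the completion of $\kappa(z)$. For this we may enlarge $\kappa$ so that its value group is $\RR$. After rescaling $z$ and $y$ by elements of $\kappa^\times$ we have $s=0$, $w(\beta)=0$ and $w(\alpha)\ge0$. A root would reduce to a solution of
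\[
y^2-cz^ky=\tilde\beta
\]
in $\tilde\kappa(z)$. Here $\tilde\kappa$ is the residue field of the valuation ring of $\kappa$, $c\in\tilde\kappa$, and $\tilde\beta$ is a non-zero polynomial involving only odd powers of $z$. If $c=0$ this is impossible, since $\tilde\beta$ has odd degree. If $c\ne0$, then $u=y/(cz^k)$ satisfies $u^2-u=\tilde\beta/(c^2z^{2k})$. The right side has a pole of odd order at $0$ or at $\infty$, while all poles of $u^2-u$ have even order. This is again impossible.
\end{proof}

\end{document}
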